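\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}\newcommand{\IR}{\mathbb{R}}\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CF}{\mathcal{F}}\newcommand{\CG}{\mathcal{G}}\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}\newcommand{\CO}{\mathcal{O}}\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}\newcommand{\CU}{\mathcal{U}}\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\CX}{\mathcal{X}}\newcommand{\CY}{\mathcal{Y}}
\newcommand{\eins}{\mathbf{1}}\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\cstar}{\ensuremath{\mathrm{C}^*}}
\DeclareMathOperator{\ad}{Ad}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Emb}{Emb}\DeclareMathOperator{\Aff}{Aff}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ext}{Ext}
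\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremi}{Theorem}\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{rem}[theorem]{Remark}

\title[Homotopy type of automorphism groups]{The homotopy type of the automorphism group of a classifiable \cstar-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines the weak homotopy type of the automorphism group of every unital, stably finite, classifiable \cstar-algebra $A$.
The main result identifies it with that of the group of compatible pairs formed by an automorphism of $A\otimes\CO_\infty$ and an automorphism of the trace simplex.
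This provides the stably finite counterpart of Dadarlat's theorem on Kirchberg algebras.
Along the way we prove, without the UCT and equivariantly for countable amenable groups, that the homotopy groups of spaces of embeddings are Kasparov groups.
The argument rests on the stable uniqueness theorem of Gabe and Szab\'o.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Locally trivial bundles with fibre a \cstar-algebra $A$ are governed by the homotopy type of $\Aut(A)$ in the point-norm topology.
For the compact operators this observation leads to Dixmier--Douady theory.
The homotopy groups of $\Aut(A)$ were later computed for UHF algebras by Thomsen \cite{Tho87} and for AF algebras by Nistor \cite{Nis88}.
The irrational rotation algebras and related inductive limits were studied in \cite{ER93,BEEK98}, and Dadarlat--Pennig \cite{DP16} settled the strongly self-absorbing case.
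The definitive result for purely infinite algebras is due to Dadarlat \cite{Dad07}.
It asserts that every unital Kirchberg algebra $A$ satisfies
\begin{equation*}\tag{$*$}
\pi_n(\Aut(A))\cong KK(C_\nu A,S^{n+1}A),\quad n\geq1,
\end{equation*}
where $C_\nu A$ is the mapping cone of the unital inclusion $\IC\to A$.

Kirchberg algebras make up one half of the class of \emph{classifiable} \cstar-algebras, i.e., the separable, simple, nuclear, $\CZ$-stable ones satisfying the UCT.
The stably finite half is by now well understood.
Unital embeddings are classified up to approximate unitary equivalence \cite{CGSTW}.
Asymptotic unitary equivalence has been studied by Lin \cite{Lin11} and Gabe--Miller \cite{GM26}.
There is also a rigidity theorem without the UCT \cite{Sch24}, and a recent classification of strongly outer actions \cite{Act26}.
To our knowledge, however, the homotopy type of $\Aut(A)$ has remained undetermined beyond special families such as those above.
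Dadarlat's method does not carry over, since it depends on forming direct sums of endomorphisms inside $A$.
Traces forbid this.
They also create real-valued obstructions to asymptotic unitary equivalence, which Kasparov theory does not see.

The aim of this paper is to solve this problem for unital algebras.
Let $\tr_A:K_0(A)\to\Aff T(A)$ be the pairing map, and let $\CT(A)$ be the group of unital order automorphisms of $\Aff T(A)$ in the point-norm topology.
We identify $K_0(A\otimes\CO_\infty)$ with $K_0(A)$ and set
\[
\CG(A)=\{(\sigma,\gamma)\in\Aut(A\otimes\CO_\infty)\times\CT(A)\mid \gamma\circ\tr_A=\tr_A\circ K_0(\sigma)\}.
\]

\begin{theoremi}\label{thmA}
Let $A$ be a unital, stably finite, classifiable \cstar-algebra.
Then the homomorphism
\[
\Aut(A)\to\CG(A),\quad \phi\mapsto(\phi\otimes\id_{\CO_\infty},\Aff(\phi))
\]
is a weak homotopy equivalence.
In particular, for all $n\geq1$,
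\[
\pi_n(\Aut(A))\cong KK(C_\nu A,S^{n+1}A)\oplus\pi_n(\CT_0(A)),
\]
where $\CT_0(A)\subseteq\CT(A)$ is the subgroup fixing the range of $\tr_A$ pointwise.
\end{theoremi}

Thus $A$-bundles over a CW complex correspond bijectively to principal $\CG(A)$-bundles.
If $K_0(A)$ separates traces, for instance if $A$ is monotracial or has real rank zero, then $(*)$ holds verbatim, and we prove this without the UCT.
For the most general version, see Theorem~\ref{thm:main}.
Behind it lies a result on embeddings which needs neither the UCT nor simplicity of the domain, and which allows for group actions.

\begin{theoremi}\label{thmB}
Let $G$ be a countable amenable group.
Let $\alpha:G\curvearrowright A$ be a properly outer action on a unital, separable, nuclear \cstar-algebra.
Let $\beta:G\curvearrowright B$ be an equivariantly $\CZ$-stable action on a unital, separable, simple, exact \cstar-algebra with $T(B)\neq\emptyset$.
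Then two embeddings $(A,\alpha)\to(B\otimes\CK,\beta\otimes\id)$ are homotopic if and only if they have the same class in $KK^G(A,B)$.
For $n\geq 1$, the $n$-th homotopy group of the space of embeddings is $KK^G(A,S^nB)$ at every base point.
\end{theoremi}

Embeddings are meant in the cocycle sense of Definition~\ref{def:morphism}.
For nuclear $B$, equivariant $\CZ$-stability follows from $\CZ$-stability of $B$ by the preprint \cite{OAI26}, but we will not use this.

Let us describe the method and its sources.
The key idea comes from Gabe and Szab\'o \cite{GS}: a trivial equivariant Cuntz pair is undone by a path of unitaries \emph{starting at the unit}, after one adds a representation that can be found ``at infinity''.
Such paths lift along quotient maps.
We show that a trace-kernel ideal of continuous paths, taken relative to a closed subset of a parameter space, already contains the representation to be added.
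Stable uniqueness then becomes a lifting theorem with exact boundary conditions.
Classifying lifts along a trace-kernel extension is the strategy of Schafhauser \cite{Sch20} and \cite{CGSTW}, and the removal of the stabilizing summand should be compared with Szab\'o's theorem \cite{Sza26}.
Our passage from endomorphisms to automorphisms follows the plan of \cite{Sch24}.
The remaining ingredient is that, in the uniform $2$-norm, a space can be retracted onto a subcomplex by a \emph{random} retraction.
This is in the spirit of the contractibility results of Popa--Takesaki \cite{PT93}, and it is the reason why the real-valued obstructions disappear from the answer.

The article is organized as follows.
The first section fixes notation and records the results that we quote.
In the second section we put the stable uniqueness theorem in a form where the added representation is scalar.
In the third section we remove this representation and obtain the lifting theorem.
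The fourth section introduces random retractions and proves Theorem~\ref{thmB}.
In the fifth and final section, where the group is trivial, we deduce Theorem~\ref{thmA}.

\section{Preliminaries}

\begin{nota}
Throughout, $G$ is a countable amenable group, and a $G$-algebra is a \cstar-algebra with a $G$-action.
The action is trivial on $\CK$, on $\CZ$ and on function spaces, and $S^nD=C_0(\IR^n)\otimes D$.
For a $G$-algebra $D$, let $D[G]=\bigoplus_{g\in G}DU_g$ be the algebraic crossed product.
An element $dU_g$ is \emph{homogeneous of degree $g$}, and its norm is $\|d\|$.
We write $\CU(\eins+D)$ for the unitaries in the unitization with scalar part $1$.
For non-separable $D$, the group $KK^G(A,D)$ is the inductive limit over separable invariant subalgebras of $D$.

We call $\alpha:G\curvearrowright A$ \emph{properly outer} if
\[
\inf\{\|da\alpha_g(d)\|\mid d\in C_+,\ \|d\|=1\}=0
\]
for all $g\neq1$, all $a\in A$ and all nonzero hereditary subalgebras $C\subseteq A$.
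This is vacuous for $G=\{1\}$, and it holds for outer actions on simple algebras \cite[Lemma 1.1]{Kis81}.
\end{nota}

\begin{defi}\label{def:morphism}
Let $A$ be a unital $G$-algebra.
A \emph{morphism} $\phi:A\to D$ is a degree-preserving $*$-homomorphism $A[G]\to D[G]$.
An \emph{embedding} is an injective morphism.
Morphisms are contractive on homogeneous elements, and we give them the topology of pointwise norm convergence on such elements.

Writing $\phi(U_g)=u_gU_g$, one sees that unital morphisms are the same as unital cocycle morphisms $(\phi,u)$.
Every cocycle representation $(\phi,u)$ yields the morphism $aU_g\mapsto\phi(a)u_gU_g$, which forgets the cocycle on $\eins-\phi(\eins)$.
For trivial $G$, morphisms are just $*$-homomorphisms.
\end{defi}

\begin{defi}
Let $A$ be separable and unital, and let $I$ be an invariant ideal in $D$.
Two morphisms $\phi,\psi:A\to D$ form a \emph{Cuntz pair} over $I$ if $\phi-\psi$ takes values in $I[G]$.
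The Hilbert module $\phi(\eins)I$ carries the action $b\mapsto\phi(U_g)bU_g^*$, and similarly for $\psi$.
These two modules and the operator $\psi(\eins)\phi(\eins)$ between them form a Kasparov cycle.
Its class is denoted by $[\phi,\psi]\in KK^G(A,I)$.
\end{defi}

We use the standard rules for these classes without comment.
They are natural and homotopy invariant, and $[\phi,\psi]+[\psi,\chi]=[\phi,\chi]$.
One has $[\ad(w)\phi,\phi]=0$ for $w\in\CU(\eins+I)$, and the image of $[\phi,\psi]$ in $KK^G(A,D)$ is $[\phi]-[\psi]$.
For separable $I$, every element of $KK^G(A,I)$ comes from a pair of morphisms into $\CM(I\otimes\CK)$ by \cite{Tho98}.

\begin{theorem}[{\cite[Theorem 5.4 and Corollary 3.12]{GS}}]\label{thm:GS}
Let $A$ and $(D,\beta)$ be separable $G$-algebras.
All cocycle representations below go from $A$ to $\CM(D\otimes\CK)$.
\begin{enumerate}
\item Let $(\phi,u),(\psi,v)$ be a Cuntz pair with class $0$.
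Assume it is anchored, i.e., $((0,u),(0,v))$ is homotopic to $((0,\eins),(0,\eins))$.
Then there are a cocycle representation $(\chi,y)$ and a norm-continuous path $w_r\in\CU(\eins+M_2(D\otimes\CK))$ with $w_0=\eins$ that asymptotically conjugates $(\phi,u)\oplus(\chi,y)$ to $(\psi,v)\oplus(\chi,y)$.
\item Let $A$, $(\chi,y)$ and $(\rho,\lambda)$ be unital.
Suppose that every function $(a,g)\mapsto b^*\chi(a)y_g\beta_g(b)$ with $b\in D\otimes\CK$ is a pointwise limit of functions $x^*\rho(a)\lambda_g\beta_g(x)$ with $x\in D\otimes\CK$.
Then a norm-continuous path of multiplier unitaries asymptotically conjugates $(\chi,y)^\infty\oplus(\rho,\lambda)^\infty$ to $(\rho,\lambda)^\infty$, with all differences lying in $D\otimes\CK$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:exact}
For every separable nuclear $G$-algebra $A$, the functor $KK^G(A,-)$ turns each extension of $G$-algebras into a long exact sequence.
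\end{theorem}
\begin{proof}
By Higson--Kasparov \cite{HK01}, $\IC$ is $KK^G$-equivalent to a nuclear proper $G$-algebra, and hence so is $A$.
For such algebras Kasparov--Skandalis \cite[Section 5 and Appendix]{KS03} proved half-exactness, which gives long exact sequences by homotopy invariance.
The non-separable case follows by taking inductive limits.
\end{proof}

\begin{rem}\label{rem:Z}
We recall two facts about the Jiang--Su algebra.
\begin{enumerate}
\item Any two unital embeddings $\CZ\to\CZ\otimes\CZ$ are homotopic \cite{DW09,Win11}.
Hence a unital separable $\CZ$-stable algebra $B\cong B\otimes\CZ^{\otimes\infty}$ admits a continuous, asymptotically central path of unital embeddings of $\CZ$.
Moreover, if an action on $B$ is equivariantly $\CZ$-stable, then $B\to B\otimes\CZ$, $b\mapsto b\otimes\eins$, is a homotopy equivalence.
The homotopies can be taken to consist of injective unital morphisms that preserve all traces.
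\item A $\CZ$-stable algebra has almost unperforated Cuntz semigroup.
If it is unital and exact, $b$ is full, and $d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$, then $a\precsim b$.
Also, $\CZ$ contains a positive contraction whose spectral distribution is Lebesgue measure on $[0,1]$.
See \cite{Ror04,Haa14}.
\end{enumerate}
\end{rem}

\begin{nota}\label{nota:path}
Let $(B,\beta)$ be a unital, separable, simple, exact, $\CZ$-stable $G$-algebra with $T(B)\neq\emptyset$.
Let $X$ be a compact metrizable space, let $Y\subseteq X$ be closed and possibly empty, and put $D=C(X,B)$.
For $d\in D$ set
\[
\|d\|_2=\max_{\tau\in T(D)}\tau(d^*d)^{1/2},\qquad \|d\|_Y=\max\{\|d\|_2,\|d|_Y\|\}.
\]
We work with the algebra of \emph{continuous paths}
\[
D_\infty=C_b([0,\infty),D)/C_0([0,\infty),D)
\]
and the seminorm $\|x\|_Y=\limsup_t\|x_t\|_Y$ on it.
The null space $J$ of this seminorm is an invariant ideal.
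Let $q:D_\infty\to D^\infty=D_\infty/J$ be the quotient map.
Let $j:D\to D_\infty$ be the constant embedding, and put $\iota=q\circ j$.

The paths that are Cauchy for $\|\cdot\|_Y$ define a \cstar-subalgebra $\overline D\subseteq D^\infty$.
The traces of $D$ extend to $\overline D$, and so does the restriction map $D\to C(Y,B)$.
A \emph{reparametrization} is a continuous map $\eta:[0,\infty)\to[0,\infty)$ with $\eta(t)\to\infty$.
It induces endomorphisms $\eta^*$ of $D_\infty$ and $D^\infty$, which fix $D$ and $\overline D$ pointwise, respectively.
\end{nota}

\begin{lemma}\label{lem:diag}
Let $r\mapsto x_i^r$, $i\in\mathbb N$, be bounded norm-continuous maps $[0,\infty)\to D_\infty$.
Suppose that we are given countably many $*$-polynomials $P$ in the variables $\beta_g(x_i)$ with coefficients in $D_\infty$.
Then there are $x_i\in D_\infty$ such that
\[
\|P(x)\|\leq\limsup_r\|P(x^r)\|\quad\text{and}\quad\|P(x)\|_Y\leq\limsup_r\|P(x^r)\|_Y
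\]
for all of these polynomials.
\end{lemma}
\begin{proof}
Lift the given maps to bounded norm-continuous maps into $C_b([0,\infty),D)$, and lift the coefficients.
By compactness of $[0,m]$ there are $t_m\nearrow\infty$ such that $\|P(x^r)_t\|\leq\|P(x^r)\|+1/m$ for the first $m$ polynomials, all $r\leq m$ and all $t\geq t_m$, and likewise for $\|\cdot\|_Y$.
Choose a continuous function $r(t)\to\infty$ with $r(t)\leq m$ on $[t_m,t_{m+1}]$, and set $x_{i,t}=x^{r(t)}_{i,t}$.
\end{proof}

\begin{cor}\label{cor:diag}
\begin{enumerate}
\item For every separable invariant subalgebra $J_0\subseteq J$, some invariant positive contraction $e\in J$ acts as a unit on $J_0$.
\item The unit ball of $D^\infty$ is complete for $\|\cdot\|_Y$.
\item Every separable subset of $D_\infty$ commutes with a copy of $\CZ$ given by a path of unital embeddings $\CZ\to D$.
Hence the Cuntz semigroup of $D_\infty$ is almost unperforated.
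\end{enumerate}
\end{cor}
\begin{proof}
For (i), take an approximately invariant approximate unit of $J_0$ from Kasparov's lemma \cite[Lemma 1.14]{GS}, interpolate linearly, and apply Lemma~\ref{lem:diag}.
For (ii), do the same with contractive lifts of a Cauchy sequence.
For (iii), run through the path in Remark~\ref{rem:Z}(i) fast enough.
Then every separable subset of $D_\infty$ lies in a $\CZ$-stable subalgebra, so Remark~\ref{rem:Z}(ii) applies.
\end{proof}

The next lemma is a controlled form of an argument of Kirchberg and Phillips \cite[Proposition 1.3.7]{Phi00}.

\begin{lemma}\label{lem:reparam}
Let $A$ be separable and unital.
Let $\psi:A\to D_\infty$ be a morphism that is unitarily equivalent to $\eta^*\psi$ for every reparametrization $\eta$.
Then $\ad(W)\psi=j\Phi$ for a morphism $\Phi:A\to D$ and a unitary $W\in D_\infty$.
If the equivalences are implemented in $\CU(\eins+J)$, then one can arrange $q(W)\in\overline D$ and $\|W-\eins\|_Y\leq1$.
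\end{lemma}
\begin{proof}
Represent each homogeneous $\psi(c)$ by a path $\psi_t(c)$.
Let $\CF$ be a finite set of homogeneous elements and $\eps>0$.
We claim that for all sufficiently large $a$ and all $b>a$ there is a continuous path $w:[a,b]\to\CU(D)$ with $w_a=\eins$ and
\[
\|w_t\psi_t(c)w_t^*-\psi_a(c)\|<\eps,\quad c\in\CF,\ t\in[a,b].
\]
Under the additional hypothesis we also claim $\|w_t-\eins\|_Y<\eps$.

Otherwise the claim fails on disjoint intervals $[a_k,b_k]$ tending to infinity.
Choose $\eta$ equal to $a_k$ on $[a_k,b_k]$, and a path of unitaries $v_t$ implementing $\ad(v)\psi=\eta^*\psi$.
Then $w_t=v_{a_k}^*v_t$ works on $[a_k,b_k]$ for large $k$, a contradiction.

Now take increasing finite sets $\CF_k$ whose union is dense in every degree.
Choose $t_k\nearrow\infty$ and paths $w^k$ on $[t_k,t_{k+1}]$ as in the claim for $(\CF_k,2^{-k})$, $k\geq1$.
Put $W_t=w^1_{t_2}\cdots w^{k-1}_{t_k}w^k_t$ on $[t_k,t_{k+1}]$.
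Then $W_t\psi_t(c)W_t^*$ converges for every $c$, and the limit defines $\Phi$.
Under the additional hypothesis, $W_t$ is Cauchy for $\|\cdot\|_Y$ and stays within distance $1$ of $\eins$.
\end{proof}

From now on our blanket assumption is that $(A,\alpha)$ is a unital, separable, nuclear $G$-algebra with $\alpha$ properly outer.
Except in the second section, $B$ and $D$ are as in Notation~\ref{nota:path}.

\section{Stable uniqueness relative to a scalar representation}

\begin{nota}\label{nota:rho}
Choose a sequence of pure states of $A$, each occurring infinitely often, whose GNS representations have a faithful direct sum $(\pi_0,H_0)$.
Extend each of these states to $A[G]$ by letting it vanish in degrees $g\neq1$.
The direct sum of the GNS representations of the extended states is the regular representation $\pi_1$ on $H_1=\ell^2(G)\otimes H_0$, given by
\[
\pi_1(aU_g)(\delta_h\otimes\xi)=\delta_{gh}\otimes\pi_0(\alpha_{gh}^{-1}(a))\xi .
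\]
Put $H=H_1\oplus\ell^2$ and $\pi=\pi_1\oplus0$.
For any $G$-algebra $D$ we obtain a morphism
\[
\rho:A\to\CM(D\otimes\CK(H)),\quad \rho(c)=(\eins\otimes\pi(c))U_g\quad\text{for $c$ of degree $g$}.
\]
We define $\rho_1$ in the same way from $\pi_1$, and we identify $\rho\oplus\rho$ with $\rho$.
\end{nota}

In this section $(D,\beta)$ is any separable $G$-algebra and $L$ is a separable Hilbert space.

\begin{lemma}\label{lem:absorb}
Let $\chi:A\to\CM(D\otimes\CK(L))$ be a morphism.
There is a norm-continuous path of unitaries $W_r:(L\oplus H)\otimes D\to H\otimes D$ such that $\ad(W_r)(\chi\oplus\rho)$ forms a Cuntz pair with $\rho$ for every $r$, and converges to $\rho$ as $r\to\infty$.
\end{lemma}
\begin{proof}
Apply Kasparov's stabilization theorem to the range and the kernel of $(\chi\oplus\rho)(\eins)$.
This reduces the claim to the absorption by $\rho_1$ of a unital cocycle representation $(\chi,y)$ into $\CM(D')$, where $D'=D\otimes\CK(H_1)$.
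Since $\rho_1$ is its own infinite repeat, it suffices to check the hypothesis of Theorem~\ref{thm:GS}(ii).

Let $b\in D'$ and let $F\subseteq G$ be finite.
As $A$ is nuclear, Kasparov's absorption theorem \cite{Kas80} provides an isometry $V:D'\to H_0\otimes D'$ such that $V^*\pi_0(\cdot)V$ is as close as we like to $\chi$ on any given finite set.
Put
\[
x=|F|^{-1/2}\sum_{h\in F}\delta_h\otimes\beta_h(V)y_h^*b\ \in\ H_1\otimes D'.
\]
The cocycle identity gives
\[
\langle x,\pi_1(aU_g)\beta_g(x)\rangle=\frac1{|F|}\sum_{h\in F\cap gF}b^*y_h\,\beta_h\big(V^*\pi_0(\alpha_h^{-1}(a))V\big)\,y_h^*y_g\beta_g(b).
\]
Each summand is close to $b^*\chi(a)y_g\beta_g(b)$ if $V$ is well chosen, and $|F\cap gF|/|F|$ is close to $1$ for a F{\o}lner set $F$.
Finally, a unitary $H_1\otimes H_1\cong H_1$ carrying $\pi_1\otimes\eins$ to $\pi_1$ turns $x$ into an element of $D'$, as required.
\end{proof}

\begin{prop}\label{prop:stable}
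\begin{enumerate}
\item Every element of $KK^G(A,D)$ is of the form $[\sigma,\rho]$.
\item Let $\phi,\psi:A\to\CM(D\otimes\CK(L))$ be a Cuntz pair with $[\phi,\psi]=0$.
Then there is a norm-continuous path $w_r\in\CU(\eins+D\otimes\CK(L\oplus H))$ with $w_0=\eins$ and $\ad(w_r)(\phi\oplus\rho)\to\psi\oplus\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
(i): Write the element as $[\phi,\chi]$ and take $W_r$ for $\chi$ from Lemma~\ref{lem:absorb}.
The path shows that $[\ad(W_0)(\chi\oplus\rho),\rho]=0$.
Hence $\sigma=\ad(W_0)(\phi\oplus\rho)$ works.

(ii): We may add copies of $\rho$ at any stage.
The pair of projections $\phi(\eins),\psi(\eins)$ has class $0$ in $K_0(D)$.
Apply Theorem~\ref{thm:GS}(i) and Kasparov stabilization to the algebra $\IC$ and the trivial group.
After adding $\rho$, this shows that the two projections are conjugate by a unitary in the identity component of $\CU(\eins+D\otimes\CK)$.
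So we may assume $\phi(\eins)=\psi(\eins)$, and that the range of this projection is isomorphic to $\ell^2\otimes D$.

On this range we have unital cocycle representations $(\phi,u)$ and $(\psi,v)$.
The pair formed by $(\phi,u)\oplus(0,v)$ and $(\psi,v)\oplus(0,u)$ has class $0$.
It is anchored, because a rotation connects $u\oplus v$ to $v\oplus u$; see \cite[Lemma 1.10]{GS}.
Apply Theorem~\ref{thm:GS}(i) and pass to the associated morphisms.
We obtain a morphism $\chi$ and a path $w'_r$ from $\eins$ with $\ad(w'_r)(\phi\oplus\chi)\to\psi\oplus\chi$.
With $W_r$ as in Lemma~\ref{lem:absorb}, the path $w_r=(\eins\oplus W_r)(w'_r\oplus\eins)(\eins\oplus W_r)^*$ has the required properties.
\end{proof}

\section{From stable uniqueness to a lifting theorem}

\begin{defi}
A morphism $\theta:A\to D^\infty$ is \emph{faithful} if
\[
\liminf_{t}\min_{\tau\in T(D)}\tau(f_t)>0
\]
whenever $f\in D_\infty$ is a positive lift either of $\eins-\theta(\eins)$ or of $\theta(a)$ for some nonzero $a\in A_+$.
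A \emph{lift} of $\theta$ is a morphism $\psi:A\to D_\infty$ with $q\psi=\theta$.
\end{defi}

Fix a faithful morphism $\theta$.
Consider the graded $*$-algebra
\[
E=q^{-1}(\theta(A[G]))\subseteq D_\infty[G]
\]
and the surjection $p=\theta^{-1}\circ q:E\to A[G]$, whose kernel is $J[G]$.
The next lemma plays the role of containment at infinity in \cite[Section 3]{GS}.

\begin{lemma}\label{lem:s}
Let $\omega$ be either the zero functional on $A[G]$ or one of the extended pure states in Notation~\ref{nota:rho}.
Let $e\in J$ be a positive contraction, and let $\CF\subset E$ be a countable set of homogeneous elements.
Then there is $s\in J$ with
\[
s^*s=e\quad\text{and}\quad s^*cs=\omega(p(c))e\quad\text{for all }c\in\CF.
\]
\end{lemma}
\begin{proof}
We first solve these equations approximately, for a finite set $\CF$ of contractions and a tolerance $\eps>0$.

If $\omega=0$, put $\bar d=\eins-\theta(\eins)$.
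Otherwise put $\bar d=\theta(d)$, where $d\in A_+$ has norm one and
\[
\|d\,p(c)\,d-\omega(p(c))d^2\|<\eps,\quad c\in\CF.
\]
For $c$ of degree $1$, such an element exists by excision \cite{AAP86}.
An estimate of this kind persists, up to $4\delta$, for all positive contractions in the hereditary subalgebra generated by $(d-1+\delta)_+$.
We can therefore treat the other $c\in\CF$ one at a time by proper outerness.

Lift $\bar d$ to a positive contraction $f\in D_\infty$.
Choose homogeneous elements $y_c\in J[G]$ and then a positive contraction $h\in J$ such that
\[
\|fcf-\omega(p(c))f^2-y_c\|<\eps\quad\text{and}\quad\|hy_c-y_c\|<\eps,\quad c\in\CF.
\]
The element $f'=(\eins-h)^{1/2}f(\eins-h)^{1/2}$ is another lift of $\bar d$.
We claim that for each $\delta>0$ there is a contraction $s\in J$ with
\begin{equation}\label{eq:claim}
\|s^*s-e\|\leq3\delta\quad\text{and}\quad\|f's-s\|\leq\delta.
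\end{equation}
Since $f'\leq\eins-h$, this forces $hs\to0$ and $fs-s\to0$ as $\delta\to0$.
Hence $\|s^*cs-\omega(p(c))e\|<3\eps$ for small $\delta$, which is the desired approximate solution.

To prove \eqref{eq:claim}, pick continuous functions $k,k':[0,1]\to[0,1]$ vanishing on $[0,1-\delta]$ with $k(1)=1$ and $k'k=k$.
By faithfulness, $\tau(k(f'_t))$ is bounded away from zero for large $t$, uniformly in $\tau$.
On the other hand, $d_\tau((e_t-\delta)_+)\to0$ uniformly in $\tau$.
For large $n$, Remark~\ref{rem:Z}(ii) therefore gives $(e-\delta)_+\otimes\eins_3\precsim k(f')$ in $C([n-1,n+1],D)$.
So there are contractive rows $r_n$ over this algebra with
\[
r_n^*r_n=(e-2\delta)_+\otimes\eins_3\quad\text{and}\quad k'(f')r_n=r_n.
\]
Let $(\chi_n)$ be a partition of unity with $\chi_n$ supported in $[n-1,n+1]$.
Sum $\chi_n^{1/2}r_n$ separately over even and over odd $n$.
The two resulting rows show that $3[(e-2\delta)_+]\leq2[k'(f')]$ in the Cuntz semigroup of $D_\infty$.
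By Corollary~\ref{cor:diag}(iii), $(e-2\delta)_+\precsim k'(f')$.
Thus there is $s$ with $s^*s=(e-3\delta)_+$ and $ss^*\in\overline{k'(f')D_\infty k'(f')}$, and this element satisfies \eqref{eq:claim}.

Now let $\CF=\bigcup_m\CF_m$ be an increasing union of finite self-adjoint sets.
Choose approximate solutions $s_m$ recursively, with tolerances tending to zero.
At stage $m+1$, include the elements $c^*s_ms_m^*c\in J$ for $c\in\CF_m\cup\{\eins\}$ in the finite set.
This ensures that $s_m^*cs_{m+1}\to0$ for all $c\in\CF\cup\{\eins\}$.
As in \cite[Lemma 3.9]{GS}, the formula $s_{m+r}=(1-r)^{1/2}s_m+r^{1/2}s_{m+1}$ then defines a continuous path of approximate solutions.
Lemma~\ref{lem:diag} finishes the proof.
\end{proof}

\begin{nota}
Let $D_0\subseteq D_\infty$ be a separable unital invariant subalgebra with $\theta(A[G])\subseteq q(D_0)[G]$.
Every separable subset of $D_\infty$ lies in such a subalgebra.
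Put $J_0=J\cap D_0$, $E_0=E\cap D_0[G]$ and $L=\IC\oplus H$.
For $c\in E_0$ let
\[
\hat c=c\oplus\rho(p(c))\in\CM(D_\infty\otimes\CK(L))[G].
\]
The elements $\hat c+k$ with $c\in E_0$ and $k\in(J_0\otimes\CK(L))[G]$ form a graded $*$-algebra $\hat E_0$.
Its part of degree $1$ is a \cstar-algebra.
\end{nota}

\begin{lemma}\label{lem:Lambda}
There is a graded $*$-homomorphism $\Lambda:\hat E_0\to E$ that satisfies $\Lambda(\hat c)=c$ for $c\in E_0$ and maps $(J_0\otimes\CK(L))[G]$ into $J[G]$.
\end{lemma}
\begin{proof}
Let $e\in J$ be an invariant positive contraction acting as a unit on $J_0$.
Decompose $(\pi,H)$ into the GNS representations of the extended pure states and infinitely many one-dimensional zero representations.
Let $\zeta_i$ be the corresponding unit vectors, and $\omega_i=\langle\zeta_i,\pi(\cdot)\zeta_i\rangle$.
Lemma~\ref{lem:s} recursively gives $s_i\in J$ with
\[
s_i^*s_l=\delta_{il}\,e\quad\text{and}\quad s_i^*cs_l=\delta_{il}\,\omega_i(p(c))e,\quad c\in E_0.
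\]
Here the relations for $i<l$ are obtained by including the elements $c^*s_is_i^*c\in J$ at stage $l$, for $c=\eins$ and for $c$ in a countable dense set.

Define $s_{\zeta_i}=s_i$, and $s_{\pi(p(c))\zeta_i}=cs_iU_g^*$ for $c\in E_0$ of degree $g$.
Since $e$ is invariant, the displayed relations show that this extends to a bounded linear map $H\ni\xi\mapsto s_\xi\in J$ with
\begin{equation}\label{eq:s}
s_\xi^*s_\eta=\langle\xi,\eta\rangle e\quad\text{and}\quad cs_\xi=s_{\pi(p(c))\xi}U_g\quad\text{for $c\in E_0$ of degree $g$}.
\end{equation}
In particular $J_0[G]s_\xi=0$ for all $\xi\in H$.

Extend the map linearly to $L$ by sending the unit vector of $\IC$ to $\eins$.
Then $y\,s_\eta^*s_\xi\,y'=\langle\eta,\xi\rangle yy'$ for all $\xi,\eta\in L$ and $y,y'\in J_0[G]$.
Hence
\[
\Lambda(y\otimes|\xi\rangle\langle\eta|)=s_\xi\,y\,s_\eta^*
\]
defines a graded $*$-homomorphism $(J_0\otimes\CK(L))[G]\to J[G]$.
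By \eqref{eq:s} it satisfies $\Lambda(\hat ck)=c\Lambda(k)$.
If $\hat c$ itself lies in $(J_0\otimes\CK(L))[G]$, then $c\in J_0[G]$ and $\hat c=c\oplus0$, so $\Lambda(\hat c)=c$.
Thus $\Lambda(\hat c+k)=c+\Lambda(k)$ is a well-defined $*$-homomorphism.
\end{proof}

\begin{theorem}\label{thm:lifts}
Let $\theta:A\to D^\infty$ be a faithful morphism.
\begin{enumerate}
\item If $[\theta]$ lies in the image of $KK^G(A,D_\infty)$, then $\theta$ has a lift.
\item If $\phi$ is a lift and $x\in KK^G(A,J)$, then there is a lift $\psi$ with $[\psi,\phi]=x$.
\item If $\phi,\psi$ are lifts with $[\phi,\psi]=0$ in $KK^G(A,J)$, then $\psi=\ad(w)\phi$ for some $w\in\CU(\eins+J)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i): By Proposition~\ref{prop:stable}(i), write a preimage of $[\theta]$ as $[\sigma,\rho]$, where $\sigma-\rho$ takes values in $(D_\infty\otimes\CK(H))[G]$.
Then $[0\oplus q\sigma,\theta\oplus\rho]=0$ over some separable subalgebra of $D^\infty$.
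After adding $\rho$ to $\sigma$, Proposition~\ref{prop:stable}(ii) gives a path $w_r\in\CU(\eins+D^\infty\otimes\CK(L))$ with
\[
\ad(w_r)(0\oplus q\sigma)\to\theta\oplus\rho.
\]
Since $w_0=\eins$, it lifts to a path $\tilde w_r\in\CU(\eins+D_\infty\otimes\CK(L))$.
Put $\Sigma_r=\ad(\tilde w_r)(0\oplus\sigma)$.

Let $c$ run through the homogeneous elements of a countable graded $\mathbb Q[i]$-$*$-subalgebra of $A[G]$ that is dense in every degree.
Choose homogeneous $c'\in E$ with $p(c')=c$.
The difference $\Sigma_r(c)-\widehat{c'}$ lies in $(D_\infty\otimes\CK(L))[G]$, and its image under $q$ tends to zero.
So there are continuous paths $k_r(c)$ of homogeneous elements in $(J\otimes\CK(L))[G]$ with
\[
\|\Sigma_r(c)-\widehat{c'}-k_r(c)\|\to0.
\]
Choose $D_0$ so large that all $\widehat{c'}+k_r(c)$ lie in $\hat E_0$, and set $\psi_r(c)=\Lambda(\widehat{c'}+k_r(c))$.
Then $q\psi_r(c)=\theta(c)$.
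Moreover, $\psi_r$ is asymptotically linear, multiplicative, $*$-preserving and contractive, because $\Sigma_r$ is a morphism.
Lemma~\ref{lem:diag} and extension by continuity produce a lift.

(ii): Choose $D_0$ so large that $\phi$ maps into $E_0$ and $x$ comes from $KK^G(A,J_0)$.
Write $x=[\sigma,\rho]$ with $k(c)=\sigma(c)-\rho(c)\in(J_0\otimes\CK(H))[G]$.
The map $c\mapsto\phi(c)\oplus\sigma(c)$ is a graded $*$-homomorphism into $\hat E_0$.
Its composition with $\Lambda$ is the lift
\[
\psi(c)=\phi(c)+\Lambda(0\oplus k(c)).
\]
We compute $[\psi,\phi]$ over a separable invariant subalgebra $J_1\subseteq J$ that contains $J_0$ and all $s_\xi$, $\xi\in H$, and on which $\phi$ acts by multipliers.
By \eqref{eq:s}, the map $\xi\otimes b\mapsto s_\xi b$ identifies $H\otimes\overline{J_0J_1}$ with a closed submodule $M\subseteq J_1$.
This submodule is invariant under $\phi$ and $\psi$, which act on it as $\rho$ and $\sigma$.
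The operators $\psi(a)-\phi(a)$ and $(\psi(U_g)-\phi(U_g))\phi(U_g)^*$ lie in $\CK(M)=\overline{MM^*}$.
Hence the Hilbert module $\{f\in C([0,1],J_1)\mid f(1)\in M\}$ gives a homotopy from the cycle of $(\psi,\phi)$ to the cycle induced from $(\sigma,\rho)$.
So $[\psi,\phi]=x$.

(iii): Choose $D_0$ so large that both lifts map into $E_0$ and their class vanishes in $KK^G(A,J_0)$.
Proposition~\ref{prop:stable}(ii) gives a path $w_r=\eins+k_r\in\CU(\eins+J_0\otimes\CK(L))$ with
\[
w_r\widehat{\phi(c)}w_r^*\to\widehat{\psi(c)}.
\]
The differences lie in $(J_0\otimes\CK(L))[G]$, so this is convergence in $\hat E_0$.
Therefore the unitaries $\eins+\Lambda(k_r)\in\CU(\eins+J)$ asymptotically conjugate $\phi$ to $\psi$.
Now apply Lemma~\ref{lem:diag}.
\end{proof}

The following lifting theorem is the main result of this section.
The difficulty is to select a lift that is invariant under reparametrization, which we do by means of a homotopy pullback.

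\begin{theorem}\label{thm:genuine}
Let $\theta:A\to\overline D$ be a faithful morphism, and let $\kappa\in KK^G(A,D)$ satisfy $\iota_*\kappa=[\theta]$ in $KK^G(A,\overline D)$.
Then there is a morphism $\Phi:A\to D$ with
\[
[\Phi]=\kappa,\qquad \Phi|_Y=\theta|_Y,\qquad \tau\circ\Phi|_A=\tau\circ\theta|_A\quad(\tau\in T(D)).
\]
\end{theorem}
\begin{proof}
Let $N$ be the corner of $M_2(\overline D)$ cut out by $\eins\oplus\theta(\eins)$, with the action implemented by $U_g\oplus\theta(U_g)$.
Then $N[G]$ is the corresponding corner of $M_2(\overline D[G])$.
The diagonal entries give equivariant $*$-homomorphisms $\iota_1:D\to N$ and $\theta_2:A\to N$.
Consider the $G$-algebra
\[
P=\{(a,f,d)\in A\oplus C([0,1],N)\oplus D\mid f(0)=\theta_2(a),\ f(1)=\iota_1(d)\}.
\]
Let $e_r\in M_2$ be a path of projections from $e_{22}$ to $e_{11}$.
The homotopy $\theta\otimes e_r$ shows that $[\theta_2]=\iota_{1*}\kappa$.
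By the exact sequence of $0\to SN\to P\to A\oplus D\to0$, some $y\in KK^G(A,P)$ maps to $([\id_A],\kappa)$.

Define $P_\infty$ in the same way, with $D_\infty$ and $D^\infty$ in place of $D$ and $\overline D$.
We regard $y$ as an element of $KK^G(A,P_\infty)$.
Every reparametrization acts on $P_\infty$ and fixes $y$.
The triples $(0,0,d)$ in $P_\infty$ form a copy of $J$, with inclusion map $i$.
The kernel of the surjection $P_\infty/J\to A$ is the mapping cone of the inclusion of a full corner, so $KK^G_*(A,-)$ vanishes on it.
Moreover, the product with $y$ splits $KK^G_*(A,P_\infty)\to KK^G_*(A,A)$.
Theorem~\ref{thm:exact} therefore yields an exact sequence
\begin{equation}\label{eq:exact}
0\to KK^G(A,J)\xrightarrow{\ i_*\ }KK^G(A,P_\infty)\to KK^G(A,A).
\end{equation}

Each lift $\psi$ of $\theta$ defines a morphism
\[
\check\psi:A\to P_\infty,\quad c\mapsto\big(c,\ (\theta(c)\otimes e_r)_r,\ \psi(c)\big).
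\]
Its class maps to $[\id_A]$, and $[\check\psi]-[\check\phi]=i_*[\psi,\phi]$ for any two lifts.
By \eqref{eq:exact} and Theorem~\ref{thm:lifts}(i) and (ii), we can choose $\psi$ with $[\check\psi]=y$.
Then $[\psi]=j_*\kappa$.
For every reparametrization $\eta$, the morphism $\eta^*\psi$ is again a lift of $\theta$, and
\[
i_*[\eta^*\psi,\psi]=(\eta^*)_*y-y=0.
\]
By \eqref{eq:exact} and Theorem~\ref{thm:lifts}(iii), $\eta^*\psi$ and $\psi$ are conjugate by a unitary in $\CU(\eins+J)$.

Lemma~\ref{lem:reparam} now gives $\Phi:A\to D$ and a unitary $w\in\overline D$ with
\[
j_*[\Phi]=j_*\kappa,\qquad\iota\Phi=\ad(w)\theta,\qquad\|w|_Y-\eins\|\leq1.
\]
The unitary $w|_Y$ is an exponential, so it extends to a unitary in $D$.
Conjugating $\Phi$ by the adjoint of this extension arranges $\Phi|_Y=\theta|_Y$.

It remains to see that $j_*$ is injective.
As $C_0([0,\infty),D)$ is contractible, Theorem~\ref{thm:exact} identifies $KK^G(A,D_\infty)$ with $KK^G(A,C_b([0,\infty),D))$.
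Evaluation at $0$ then provides a left inverse to $j_*$.
\end{proof}

\section{Spaces of embeddings}

\begin{nota}
Let $\Emb(A,B)$ be the space of embeddings $A\to B\otimes\CK$.
The \emph{trace map} of $\phi\in\Emb(A,B)$ sends $a\in A$ to the function $\tau\mapsto(\tau\otimes\mathrm{Tr})(\phi(a))$ on $T(B)$.
A continuous map $X\to\Emb(A,B)$ is the same as a fibrewise injective morphism $A\to C(X,B\otimes\CK)$.
It thus has a class in $KK^G(A,C(X,B))$.
\end{nota}

Let $(X,Y)$ be a finite CW pair such that every component of $X$ meets $Y$.
We can choose a partition of unity $\chi_0,\dots,\chi_m$ on $X$, with supports $F_0,\dots,F_m$, and continuous maps $h_i:F_i\times[0,1]\to X$ such that:
\begin{itemize}
\item $\chi_0=1$ near $Y$, and $h_0(y,r)=y$ for all $y\in Y$ and $r\in[0,1]$;
\item $h_i(x,0)=x$ and $h_i(x,1)\in Y$ for all $i$ and all $x\in F_i$.
\end{itemize}
Indeed, a neighbourhood of $Y$ deforms into $Y$.
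Every other point has a neighbourhood that can be contracted and then moved along a path into $Y$.
We think of these data as a retraction that sends $x$ to $h_i(x,1)$ with probability $\chi_i(x)$.

\begin{lemma}\label{lem:random}
Let $D=C(X,B\otimes\CZ)$, and form $\overline D$ relative to $Y$.
There is a unital equivariant $*$-homomorphism $\Xi:C(Y,B)\to\overline D$ with the following properties:
\begin{enumerate}
\item $\Xi(f)|_Y=f\otimes\eins$ for all $f\in C(Y,B)$.
\item For $x\in X$ and $\tau\in T(B)$, the trace of $\Xi(f)$ at $(x,\tau)$ is $\sum_i\chi_i(x)\,\tau(f(h_i(x,1)))$.
\item The maps $f\mapsto\iota(f\otimes\eins)$ and $f\mapsto\Xi(f|_Y)$ from $C(X,B)$ to $\overline D$ are homotopic in the point-norm topology, through equivariant $*$-homomorphisms.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k\in\CZ$ be a positive contraction with Lebesgue distribution, and put $b_i=\chi_0+\dots+\chi_i$.
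For $t\geq1$ and $b\in[0,1]$, let $g_{t,b}$ be the function that equals $1$ on $[0,b]$, equals $0$ on $[b+1/t,\infty)$, and is linear in between.
The path
\[
t\mapsto\big(x\mapsto\eins\otimes g_{t,b_i(x)}(k)\big)
\]
is Cauchy in the uniform $2$-norm and equals $\eins$ on $Y$.
It defines an invariant projection $R_i\in\overline D$ that commutes with $C(X,B)$.
We have $R_0\leq\dots\leq R_m=\eins$.

With $R_{-1}=0$, the projections $Q_i=R_i-R_{i-1}$ sum to $\eins$.
Each $Q_i$ has trace $\chi_i(x)$ at $x$, and $Q_0|_Y=\eins$.
Consequently $fQ_i=0$ whenever $f\in C(X,B)$ vanishes on $F_i$.
So $fQ_i$ makes sense for $f\in C(F_i,B)$, and we may define
\[
\Xi_r(f)=\sum_{i=0}^m\big(f\circ h_i(\cdot,r)\big)Q_i,\quad f\in C(X,B),\ r\in[0,1].
\]
These are unital equivariant $*$-homomorphisms.
They depend point-norm continuously on $r$, by uniform continuity of $f\circ h_i$.
The map $\Xi_0$ is the canonical one, while $\Xi_1(f)$ depends only on $f|_Y$.
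Setting $\Xi(f|_Y)=\Xi_1(f)$ gives all three properties.
\end{proof}

\begin{prop}\label{prop:extend}
Let $\phi:Y\to\Emb(A,B)$ be continuous, and let $\kappa\in KK^G(A,C(X,B))$ restrict to $[\phi]$.
Then $\phi\otimes\eins$ extends to a continuous map $\Phi:X\to\Emb(A,B\otimes\CZ)$ whose class is the image of $\kappa$.
The trace map of $\Phi_x$ is the convex combination, with weights $\chi_i(x)$, of the trace maps of the embeddings $\phi_{h_i(x,1)}$.
\end{prop}
\begin{proof}
The projection $\phi(\eins)$ can be moved into some $C(Y,M_l(B))$ by a unitary close to $\eins$, and such a unitary extends to $X$.
After increasing $l$ and replacing $B$ by $M_l(B)$, we may thus assume that $\phi$ maps into $C(Y,B)$ and that $\phi_y(\eins)\neq\eins$ for all $y$.

Put $\theta=\Xi\circ\phi$.
All traces on $B$ are faithful and $Y\times T(B)$ is compact, so $\theta$ is faithful by Lemma~\ref{lem:random}(ii).
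By Lemma~\ref{lem:random}(iii), the image of $\kappa$ in $KK^G(A,\overline D)$ is $\Xi_*[\phi]=[\theta]$.
Now apply Theorem~\ref{thm:genuine}.
The traces show that each $\Phi_x$ is injective.
\end{proof}

The following contains Theorem~\ref{thmB}.

\begin{theorem}\label{thm:emb}
Suppose that $\beta$ is equivariantly $\CZ$-stable.
\begin{enumerate}
\item Two maps from a finite CW complex $Z$ to $\Emb(A,B)$ are homotopic if and only if they have the same class in $KK^G(A,C(Z,B))$.
If in addition their trace maps agree at every point of $Z$, then the homotopy can be chosen to keep the trace maps fixed.
\item For all $\phi\in\Emb(A,B)$ and $n\geq1$, the map
\[
\pi_n(\Emb(A,B),\phi)\to KK^G(A,S^nB),\quad\Phi\mapsto[\Phi]-[\phi],
\]
is an isomorphism.
Every class is represented by a family with constant trace map.
\end{enumerate}
\end{theorem}
\begin{proof}
By Remark~\ref{rem:Z}(i), $\phi\mapsto\phi\otimes\eins$ is a homotopy equivalence $\Emb(A,B)\to\Emb(A,B\otimes\CZ)$ that respects classes and trace maps.
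It therefore suffices to construct the required families in the latter space.

For the nontrivial direction of (i), apply Proposition~\ref{prop:extend} to $X=Z\times[0,1]$ and $Y=Z\times\{0,1\}$, with $\kappa$ pulled back from $Z$.
We can choose the maps $h_i$ so that they move only the second coordinate.
This gives the statement about traces.

The map in (ii) is additive, because $S^nB$ is the reduced part of $C(S^n,B)$ and pinching the sphere induces addition.
It is injective by (i), since a based sphere that is freely null-homotopic represents zero.
For surjectivity and the last claim, apply Proposition~\ref{prop:extend} with $X$ the $n$-sphere and $Y$ its base point.
\end{proof}

\section{The homotopy type of the automorphism group}

In this section $G$ is trivial, $Y$ is empty, and $A$ is unital, separable, simple, nuclear and $\CZ$-stable with $T(A)\neq\emptyset$.
We take $D=C(X,A)$, so that $\Aff T(D)=C(X,\Aff T(A))$.
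We need the following known facts.

\begin{theorem}[{\cite[Theorem A and Proposition 2.1]{CETW}, \cite[Sections 7 and 9]{TC}}]\label{thm:tracial}
\leavevmode
\begin{enumerate}
\item Every unital positive linear map $\Aff T(A)\to\Aff T(D)$ is induced by a unital $*$-homomorphism $A\to\overline D$.
This homomorphism is unique up to approximate unitary equivalence in $\|\cdot\|_2$.
\item In the uniform tracial sequence algebra of $D$, every unitary commuting with a separable self-adjoint set is of the form $e^{ih}$ for a self-adjoint $h$ commuting with that set.
\item The trace pairing is an isomorphism $K_0(\overline D)\cong\Aff T(D)$.
\end{enumerate}
\end{theorem}

\begin{rem}\label{rem:tracial}
Two unital $*$-homomorphisms $A\to\overline D$ with the same traces are conjugate by a unitary in our path algebra $D^\infty$.
Indeed, let $y_n$ be a sequence implementing their approximate equivalence.
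By (ii), $y_n^*y_{n+1}$ is asymptotically $e^{ih_n}$ for a bounded self-adjoint sequence $h_n$ that asymptotically commutes with the first homomorphism.
Connect $y_n$ to $y_ne^{ih_n}$ through $y_ne^{irh_n}$, and then linearly to $y_{n+1}$.
\end{rem}

\begin{lemma}\label{lem:swindle}
One has $K_1(D^\infty\cap\iota(A)')=0$, and the map $K_1(\overline D)\to K_1(\overline{D\otimes\CZ})$ is zero.
\end{lemma}
\begin{proof}
Let $z$ be a unitary matrix over $D^\infty\cap\iota(A)'$ or over $\overline D$.
In both cases the entries of $z$ commute with a unital copy of $\CZ$ in the target algebra, whose inclusion is isometric for the $2$-norms; see Corollary~\ref{cor:diag}(iii).
By completeness, this copy extends to one of the hyperfinite II$_1$ factor $\CR$.
Choose orthogonal projections $p_i\in\CR$ of trace $2^{-i}$, $i\geq1$, and form the $2$-norm convergent sums
\[
w=\sum_{i\geq1}z^{2^i}p_i,\qquad v=p_1+\sum_{i\geq1}z^{2^i}p_{i+1}.
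\]
Halving each $p_i$ writes $w$ as a product of two unitary conjugates of $v$, so $[w]=2[v]$.
On the other hand, $w=v^2(z^2p_1+\eins-p_1)$.
The last factor has class $2[zp_1+\eins-p_1]=[z]$, because $p_1$ is conjugate to $\eins-p_1$.
Hence $[z]=0$.
\end{proof}

\begin{prop}\label{prop:exist}
Suppose that $A$ satisfies the UCT.
Let $\kappa\in KK(A,C(X,A))$, and let $\gamma:X\to\CT(A)$ be continuous with $\gamma_x\circ\tr_A=\tr_A\circ K_0(\kappa_x)$ for all $x$.
Then there is a continuous map $\Phi:X\to\Emb(A,A)$ with class $\kappa$ and trace maps $\gamma_x$.
\end{prop}
\begin{proof}
Let $\theta:A\to\overline D$ induce $\gamma$.
By Theorem~\ref{thm:tracial}(iii), the class $[\theta]-\iota_*\kappa$ induces zero on $K_0$.
By Lemma~\ref{lem:swindle}, its image over $\overline{D\otimes\CZ}$ also induces zero on $K_1$.
The UCT, which passes to the inductive limits defining our groups, places this image in
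\[
\Ext\big(K_1(A),K_0(\overline{D\otimes\CZ})\big)\oplus\Ext\big(K_0(A),K_1(\overline{D\otimes\CZ})\big).
\]
The first summand vanishes because the coefficient group is divisible.
The second is killed by tensoring with $\CZ$ once more, again by Lemma~\ref{lem:swindle}.

Now apply Theorem~\ref{thm:genuine} to the faithful map $(\theta\otimes\eins\otimes\eins)\oplus0$, with $M_2(A\otimes\CZ\otimes\CZ)$ in place of $B$.
Finally, remove the two copies of $\CZ$ by Remark~\ref{rem:Z}(i).
\end{proof}

Let $\End^\times(A)$ be the space of unital endomorphisms $\phi$ of $A$ for which both $[\phi]\in KK(A,A)$ and $\Aff(\phi)$ are invertible.
The next result is a parametrized and asymptotic version of Schafhauser's rigidity theorem \cite{Sch24}.

\begin{prop}\label{prop:rigid}
Let $X$ be a closed disc and let $\phi:X\to\End^\times(A)$ be continuous.
There is a norm-continuous path $u_t\in\CU(D)$ with $u_0=\eins$ such that $\ad(u_t)\phi$ converges to a continuous family of automorphisms.
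In particular, the inclusion $\Aut(A)\subseteq\End^\times(A)$ is a weak homotopy equivalence.
\end{prop}
\begin{proof}
For a $*$-homomorphism $\psi$ from $A$ to $D$, $D_\infty$, $D^\infty$ or a matrix algebra over these, let $\tilde\psi$ be its $C(X)$-linear extension to $D$.
Write $\psi\bullet\phi=\tilde\psi\circ\phi$.
We regard $A\subseteq D$ as the constant functions, and fix $x_0\in X$.
Since $X$ is contractible, any Cuntz pair satisfies
\begin{equation}\label{eq:compose}
[\psi_1\bullet\phi,\psi_2\bullet\phi]=[\psi_1,\psi_2]\circ[\phi_{x_0}],
\end{equation}
and the analogous formula holds for single homomorphisms.
Recall that $[\phi_{x_0}]$ is invertible.

We first construct a left inverse with values in $D_\infty$.
The map $\Aff(\tilde\phi)$ is a $C(X)$-linear order automorphism of $\Aff T(D)$.
By Theorem~\ref{thm:tracial}(i), there is a unital $\theta_0:A\to\overline D$ such that $\theta_0\bullet\phi$ has the same traces as $\iota|_A$.
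By Remark~\ref{rem:tracial}, there is a unitary $y\in D^\infty$ such that $\theta=\ad(y)\theta_0$ satisfies $\theta\bullet\phi=\iota|_A$.
Hence $[\theta]=[\iota|_A]\circ[\phi_{x_0}]^{-1}$ lifts to $KK(A,D_\infty)$.

Apply Theorem~\ref{thm:lifts} to the faithful map $\theta\oplus0:A\to M_2(D^\infty)$.
Parts (i) and (ii) and formula \eqref{eq:compose} give a lift $\psi$ with $[\psi\bullet\phi,j|_A\oplus0]=0$.
By part (iii) we can conjugate $\psi$ so that $\psi\bullet\phi=j|_A\oplus0$.
Then $\psi(\eins)=\eins\oplus0$.
So we may regard $\psi$ as a unital lift $A\to D_\infty$ of $\theta$ with $\psi\bullet\phi=j|_A$.

Let $\eta$ be a reparametrization.
The unitary $z=y\,\eta^*(y)^*$ conjugates $\eta^*\theta$ to $\theta$.
It commutes with $\iota(A)$, because $(\eta^*\theta)\bullet\phi=\iota|_A=\theta\bullet\phi$.
Lift $z\oplus z^*$ to a unitary $Z\in M_2(D_\infty)$.
Then $\ad(Z)(\eta^*\psi\oplus0)$ and $\psi\oplus0$ are lifts of $\theta\oplus0$.
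By \eqref{eq:compose}, the product of their class with $[\phi_{x_0}]$ is
\[
[\ad(Z)(j|_A\oplus0),\ j|_A\oplus0]\in KK(A,J).
\]
Up to sign, this is the class of the cycle in which $A$ acts on two copies of $J$ through $j$, and whose operator is a lift of $z$.
By Lemma~\ref{lem:swindle}, this cycle is stably operator homotopic to a degenerate one.
Theorem~\ref{thm:lifts}(iii) thus shows that $\eta^*\psi\oplus0$ and $\psi\oplus0$ are unitarily equivalent.
Cutting down by $\eins\oplus0$, so are $\eta^*\psi$ and $\psi$.

Lemma~\ref{lem:reparam} now gives a unital $\psi':A\to D$ such that $\tilde\psi'\tilde\phi$ is asymptotically inner.
It follows that $\psi'$ is again a family in $\End^\times(A)$.
Repeating the argument gives $\phi'$ such that $\tilde\phi'\tilde\psi'$ is asymptotically inner.
Both $\tilde\phi$ and $\tilde\phi'$ are asymptotically unitarily equivalent to $\tilde\phi'\tilde\psi'\tilde\phi$, so $\tilde\phi\tilde\psi'$ is asymptotically inner as well.

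By the asymptotic Elliott intertwining argument \cite[Section 4]{Sza21}, an endomorphism of a unital separable \cstar-algebra that is invertible up to asymptotic unitary equivalence is asymptotically unitarily equivalent to an automorphism.
So $\ad(u_t)\tilde\phi$ converges to an automorphism of $D$ for some path $u_t$, and the limit is necessarily $C(X)$-linear.
Replacing $u_t$ by $u_0^*u_t$ proves the first claim.

The resulting homotopy stays in $\End^\times(A)$.
It stays in $\Aut(A)$ at every point where $\phi_x$ is an automorphism.
Hence every map $(X,\partial X)\to(\End^\times(A),\Aut(A))$ deforms into $\Aut(A)$ as a map of pairs, which proves the second claim.
\end{proof}

Write $A^\sharp=A\otimes\CO_\infty$, and identify its Kasparov groups with those of $A$.
We recall the corresponding results for this Kirchberg algebra.

\begin{theorem}[{\cite[Theorem 4.1.1]{Phi00}, \cite[Sections 4 and 5]{Dad07}}]\label{thm:KP}
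Let $C=\IC$ or $C=A^\sharp$.
The map of Theorem~\ref{thm:emb}(ii) identifies $\pi_n(\Emb(C,A^\sharp))$ with $KK(C,S^nA^\sharp)$ for $n\geq1$, and $\pi_0(\Emb(C,A^\sharp))\cong KK(C,A^\sharp)$.
The inclusion of $\Aut(A^\sharp)$ into the space $\End^\times(A^\sharp)$ of unital endomorphisms with invertible class is a weak homotopy equivalence.
Formula $(*)$ holds for $A^\sharp$.
\end{theorem}

We can now prove the main result.
Let $\Aut_T(A)$ denote the group of automorphisms that fix every trace.

\begin{theorem}\label{thm:main}
Let $A$ be a unital, separable, simple, nuclear, $\CZ$-stable \cstar-algebra with $T(A)\neq\emptyset$.
\begin{enumerate}
\item The map $\Aut_T(A)\to\Aut(A^\sharp)$ is injective on $\pi_0$ and bijective on $\pi_n$ for all $n\geq1$.
In particular, $(*)$ holds for $A$ whenever $K_0(A)$ separates traces.
\item If $A$ satisfies the UCT, then $\Aut(A)\to\CG(A)$ is a weak homotopy equivalence, and for all $n\geq1$,
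\[
\pi_n(\Aut(A))\cong KK(C_\nu A,S^{n+1}A)\oplus\pi_n(\CT_0(A)).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
We begin with (ii).
Let $\CX\subseteq\Emb(A,A)$ consist of those $\phi$ such that $[\phi]$ is invertible, $[\phi(\eins)]=[\eins]$ in $K_0(A)$, and the trace map is given by an element of $\CT(A)$.
Let $\CY$ consist of the pairs $(\sigma,\gamma)\in\Emb(A^\sharp,A^\sharp)\times\CT(A)$ such that $[\sigma]$ is invertible, $[\sigma(\eins)]=[\eins]$, and $\gamma\circ\tr_A=\tr_A\circ K_0(\sigma)$.
We claim that the natural map $F:\CX\to\CY$ is a weak homotopy equivalence.

The map $K_0(\sigma)$ is constant along paths.
Hence each path component of $\CY$ is the product of a path component of $\Emb(A^\sharp,A^\sharp)$ and a path component of a coset of $\CT_0(A)$.
By Theorem~\ref{thm:KP},
\[
\pi_n(\CY)\cong KK(A,S^nA)\times\pi_n(\CT_0(A)),\quad n\geq1.
\]
Proposition~\ref{prop:exist}, applied to a point and to spheres, shows that $F$ is surjective on all $\pi_n$.
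Here one corrects the base point along a path with constant trace map, which exists by Theorem~\ref{thm:emb}(i).

For injectivity, let $n\geq0$ and let $\phi:S^n\to\CX$ be a map such that $F\phi$ extends to the disc.
The extension provides data $(\kappa,\gamma)$ over the disc, which Proposition~\ref{prop:exist} realizes by a map $\Phi$ from the disc to $\CX$.
On the boundary, $\Phi$ and $\phi$ have the same class and the same trace maps.
By Theorem~\ref{thm:emb}(i) they are homotopic within $\CX$.
So $\phi$ is null-homotopic, and the claim follows.

Evaluation at the unit maps $\CX$ to the space of nonzero projections of class $[\eins]$ in $A\otimes\CK$.
Likewise, it maps $\CY$ to the corresponding space for $A^\sharp$.
Both maps are locally trivial fibrations, since nearby projections are conjugate by unitaries that depend continuously on them.
The base spaces are path connected, and the map between them is a weak homotopy equivalence.
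This follows from Theorems~\ref{thm:emb} and~\ref{thm:KP} with domain $\IC$.
By the long exact sequences of the fibrations, $F$ restricts to a weak homotopy equivalence between the fibres over $\eins\otimes e_{11}$.

The fibre in $\CX$ is $\End^\times(A)$, into which $\Aut(A)$ includes as a weak homotopy equivalence by Proposition~\ref{prop:rigid}.
The fibre in $\CY$ consists of the compatible pairs in $\End^\times(A^\sharp)\times\CT(A)$.
By Theorem~\ref{thm:KP} and the product description of its components, the inclusion of $\CG(A)$ into it is also a weak homotopy equivalence.
Thus $\Aut(A)\to\CG(A)$ is a weak homotopy equivalence.
The identity component of $\CG(A)$ is that of $\Aut(A^\sharp)\times\CT_0(A)$, which gives the formula.

For (i), replace $\CX$ by its subspace of embeddings whose trace map is the identity.
Replace $\CY$ by the union of those path components of $\Emb(A^\sharp,A^\sharp)$ that meet the image of this subspace.
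Then $F$ is a weak homotopy equivalence directly by Theorems~\ref{thm:emb} and~\ref{thm:KP}, with no use of the UCT.
The fibration argument is unchanged, and the deformation in Proposition~\ref{prop:rigid} preserves trace maps.
Hence $\Aut_T(A)$ is weakly equivalent to a union of path components of $\Aut(A^\sharp)$.

Finally, if $K_0(A)$ separates traces, then the path component of the identity in $\Aut(A)$ lies in $\Aut_T(A)$.
So $(*)$ for $A$ follows from $(*)$ for $A^\sharp$.
\end{proof}

\end{document}
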